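\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[authoryear,round]{natbib}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=3em}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\overline\nabla}
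\newcommand{\dd}{\,\mathrm d}

\title{Pathwise Uniqueness for the Keller--Segel Particle System\\ and the Two-Component Coulomb Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider planar Brownian particles with Coulomb interactions. Attracting particles collide, and the drift is not locally square integrable. We prove strong existence and pathwise uniqueness through binary collisions, for every strength of attraction at which a colliding pair separates again. It follows that the Keller--Segel system of $N\ge3$ particles has a unique global strong solution for $\chi\le8\pi(N-2)/(N-1)$, and hence for every subcritical $\chi$ once $N$ is large. The same holds for the two-component Coulomb gas in its whole stable range. The proof uses a distance between two solutions that is weighted by their distance to the collision set. The weight is constructed from an exact flux identity.
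\end{abstract}

\begin{quote}
\small
\noindent\textbf{MSC 2020}\quad Primary 60H10; secondary 60J60, 60K35, 92C17.
\par\noindent\textbf{Keywords}\quad Keller--Segel particle system; Coulomb gas; singular drift; strong existence; pathwise uniqueness.
\end{quote}

\section{Introduction}\label{sec1}

Let $N\ge2$ cells diffuse in the plane, each attracted by a chemical that the others emit. Put $K(z)=z/|z|^2$ for $z\ne0$, and $K(0)=0$. The positions of the cells are modelled by
\begin{equation}\label{eq:KS}
\dd X^i_t=\sqrt2\dd B^i_t-\frac{\chi}{2\pi N}\sum_{j\ne i}K(X^i_t-X^j_t)\dd t,\qquad i=1,\ldots,N,
\end{equation}
where the $B^i$ are independent planar Brownian motions and $\chi>0$. This is the particle version of the equation
\[
\partial_tf=\Delta f+\frac{\chi}{2\pi}\operatorname{div}\bigl((K*f)f\bigr),
\]
which goes back to \citet{KS}. For probability densities its critical parameter is $\chi=8\pi$; see \citet{BDP}.

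\citet{FJ} showed that pairs of particles in \eqref{eq:KS} collide with positive probability for all $N$ and $\chi$. For $\chi<2\pi N$ they constructed a weak solution up to the first collision of three or more particles. For $N\ge3$, that time is almost surely infinite exactly when $\chi\le8\pi(N-2)/(N-1)$. They also studied the law of the two-particle system in detail. \citet{CP} used Dirichlet forms to obtain existence and uniqueness results in law below the critical parameter. The collisions of the supercritical system were classified by \citet{FT}.

A related model is the two-component Coulomb gas, in which particles carry charges $s_i=\pm1$ and opposite charges attract. Its Gibbs weight $\prod_{i<j}|x^i-x^j|^{\theta s_is_j}$ is locally integrable when the inverse temperature $\theta$ is less than $2$; see \citet{LSZ}. Weak solutions of the associated dynamics were studied by \citet{MPS}. Both models have the form
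\begin{equation}\label{eq:main}
\dd X^i_t=\dd B^i_t-\frac\theta2\sum_{j\ne i}\kappa_{ij}K(X^i_t-X^j_t)\dd t,\qquad \kappa_{ij}=\kappa_{ji}\in\{-1,1\}.
\end{equation}
For the gas, $\kappa_{ij}=-s_is_j$. For \eqref{eq:KS} run at half speed, $\kappa_{ij}=1$ and $\theta=\chi/(2\pi N)$. Up to a constant factor, the distance between two isolated attracting particles is a Bessel process of dimension $2-\theta$. They therefore separate after a collision only if $\theta<2$.

The results above concern laws. To our knowledge, it has remained open whether the Brownian motions determine the particles after the first collision, even for $N=2$ and small $\theta$. The strong theory of singular drifts, due to \citet{KR} and extended to critical classes by \citet{RZ}, \citet{Kry} and \citet{KM}, does not cover $K$, which is not locally square integrable in the plane. Uniqueness in law does not decide the question either. Pathwise uniqueness can fail for weakly well-posed equations with additive noise \citep{HR}, and it can fail because of a single scale-invariant singular point \citep{BB}. In this article we prove that it holds for \eqref{eq:main} for all $\theta\in(0,2)$, as long as no three particles meet.

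For $\theta\ge1$ the drift is not absolutely integrable at a collision, so we first say what a solution is. Let $\cS\subset(\R^2)^N$ be the open set of configurations in which no three particles coincide and $x^i\ne x^j$ whenever $\kappa_{ij}=-1$. Let $\cS\cup\{\dagger\}$ be its one-point compactification. For open $O\subset\cS$, let $\cD(O)$ consist of the $\varphi\in C^\infty(O)$ such that $\nabla_i\varphi=\nabla_j\varphi$ wherever $x^i=x^j$. Write $\cD_c$ for the compactly supported members of $\cD(\cS)$. For $\varphi\in\cD_c$ the function
\[
\cG\varphi=\frac12\Delta\varphi-\frac\theta2\sum_{i<j}\kappa_{ij}K(x^i-x^j)\cdot(\nabla_i\varphi-\nabla_j\varphi)
\]
is bounded. Compactly supported functions are set to zero at $\dagger$.

\begin{definition}\label{def}
Let $B$ be a Brownian motion for a filtration satisfying the usual conditions. A solution of \eqref{eq:main} is a continuous adapted process $X$ in $\cS\cup\{\dagger\}$, started in $\cS$ and absorbed at the hitting time $\zeta$ of $\dagger$, such that
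\begin{equation}\label{eq:ito}
\varphi(X_t)=\varphi(X_0)+\int_0^t\nabla\varphi(X_s)\cdot\dd B_s+\int_0^t\cG\varphi(X_s)\dd s,\qquad\varphi\in\cD_c.
\end{equation}
\end{definition}

We call a process \emph{classical} if it satisfies \eqref{eq:main} with absolutely convergent drift integrals. By It\^o's formula, such a process is a solution once it is sent to $\dagger$ on leaving $\cS$. Our main result is the following.

\begin{theorem}[Strong existence and pathwise uniqueness]\label{thm:main}
Let $0<\theta<2$ and $x_0\in\cS$. Then \eqref{eq:main} has a solution from $x_0$ that is adapted to the completed filtration of $B$. Any two solutions from $x_0$, on the same filtered space and with the same $B$, are indistinguishable. If $\theta<1$, the solution is classical on $[0,\zeta)$.
\end{theorem}

The next condition keeps the process in $\cS$.

\begin{assumption}\label{ass}
For every $S\subset\{1,\ldots,N\}$ with $|S|\ge3$,
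\[
\delta(S):=2(|S|-1)-\theta\sum_{i,j\in S,\ i<j}\kappa_{ij}\ge2.
\]
\end{assumption}

Let $X^n$ be the strong solution from $x_0$ of \eqref{eq:main} with $K$ replaced by the Lipschitz kernel $K_n(z)=z/(|z|^2+n^{-2})$.

\begin{theorem}[Global solutions]\label{thm:global}
In the setting of Theorem \ref{thm:main}, suppose that Assumption \ref{ass} holds. Then $\zeta=\infty$ almost surely, and $\sup_{t\le T}|X^n_t-X_t|\to0$ in probability for every $T$.
\end{theorem}

\begin{corollary}[Keller--Segel system and Coulomb gas]\label{cor}
From every initial point in $\cS$, the following equations have a pathwise unique global strong solution.
\begin{enumerate}
\item The system \eqref{eq:KS} with $N\ge3$ and $0<\chi\le8\pi(N-2)/(N-1)$. This solution is classical.
\item The system \eqref{eq:KS} with $N=2$ and $0<\chi<8\pi$.
\item The two-component Coulomb gas with any $N$, any charges $s_i=\pm1$ and any $0<\theta<2$.
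\end{enumerate}
\end{corollary}

Part (i) is the full range in which \eqref{eq:KS} has no triple collision. For larger $\chi<4\pi N$, including supercritical values, Theorem \ref{thm:main} applies up to the first such collision. We prove nothing beyond that time.

The method comes from \citet{XX}, who treat square-root diffusions in an orthant. They measure the tangent process in a norm weighted by the distance to the boundary, so that the It\^o drift of the weight absorbs the singular derivative of the coefficients. We use the same principle, with the collision set in place of the boundary. Here $\nabla K$ has size $|z|^{-2}$, is not integrable along colliding paths, and always has an expanding direction. We therefore weight the difference of two solutions and take a power $p<1$, instead of estimating Malliavin derivatives in $L^2$. For two relative positions $z,z'$ of a pair, our weighted distance satisfies
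\[
V(z,z')\asymp\bigl(|z-z'|\,(|z|+|z'|)^\lambda\bigr)^p .
\]

The new step is the construction of $V$. Near the diagonal $z=z'$ it uses small moments, a device familiar from the stability theory of linear equations \citep{Kha}. The difficulty is to extend $V$ to configurations in which one solution is at a collision and the other is not. We reduce this to showing that a constant $\varpi$, defined by a hitting problem on a cylinder, exceeds $1/2$. A divergence identity and a monotone coupling give this inequality for all $\theta\in(0,2)$ at once.

Section \ref{sec2} introduces local coordinates and constructs weak solutions. Section \ref{sec3} states a stability condition ST and deduces strong well-posedness from it. Section \ref{sec4} constructs $V$, and Section \ref{sec5} uses it to verify ST. Section \ref{sec6} excludes triple collisions and finishes the proofs. An elementary barrier computation is left to the appendix.

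The positive constants $c,C$ may differ between occurrences, and $f\asymp g$ means $cg\le f\le Cg$. We fix a smooth $\psi:[0,\infty)\to[0,1]$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$.

\section{Local coordinates and smooth approximation}\label{sec2}

Fix $\bar x\in\cS$, and let $\cP$ be the set of pairs $e=\{i<j\}$ with $\bar x^i=\bar x^j$. These pairs are disjoint and attracting. Put $z_e=(x^i-x^j)/\sqrt2$, and complete $(z_e)_{e\in\cP}$ to orthonormal linear coordinates by a vector $y$. For small $r$, the closed ball of radius $2r$ about $\bar x$ lies in $\cS$ and contains no collision of any other pair. We then call the ball $B(\bar x,r)$ a \emph{chart}. On the larger ball,
\begin{equation}\label{eq:chart}
\cG=\frac12\Delta+\sum_{e\in\cP}b(z_e)\cdot\nabla_{z_e}+g\cdot\nabla,\qquad b:=-\frac\theta2K,
\end{equation}
where $g$ is smooth. The generator $\cG_n$ of $X^n$ has the same form, with $b_n=-\theta K_n/2$ and a field $g_n$. Choose $L\ge1$ to bound $|g|$, all the $|g_n|$, and the Lipschitz constant of $g$. The same $L$ works for every smaller $r$.

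A smooth function of $|x-\bar x|^2$ supported in a chart belongs to $\cD_c$. Hence countably many members of $\cD_c$ separate the points of $\cS\cup\{\dagger\}$. Moreover, if $\Gamma\subset O\subset\cS$ with $\Gamma$ compact and $O$ open, applying $\psi$ to a finite sum of such functions gives a member of $\cD_c$ that is supported in $O$ and equals $1$ near $\Gamma$. Thus \eqref{eq:ito} holds for each $\varphi\in\cD(O)$ on stochastic intervals during which $X\in\Gamma$.

In particular, while $X$ is in a closed chart, $y(X)$ solves an ordinary It\^o equation whose drift is the $y$-component of $g(X)$. Each $Z=z_e(X)$ satisfies
\begin{equation}\label{eq:pair}
\dd f(Z_t)=\nabla f(Z_t)\cdot(\dd W_t+g_t\dd t)+\Bigl(\frac12\Delta f+b\cdot\nabla f\Bigr)(Z_t)\dd t
\end{equation}
for all $f\in C^\infty(\R^2)$ with $\nabla f(0)=0$. Here $W=z_e(B)$ is a planar Brownian motion and $g_t$ is the $z_e$-component of $g(X_t)$. Any continuous adapted process satisfying \eqref{eq:pair}, with some progressive $g_t$, will be called a \emph{pair process} with noise $W$ and drift $g$.

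\begin{lemma}[Occupation near collisions]\label{lem:occ}
Let $\theta<m<2$, with the convention $0^{m-2}=\infty$.
\begin{enumerate}
\item Let $Z$ be a pair process up to a bounded stopping time $\tau$, with $|g|\le L$ and $|Z|\le r\le(m-\theta)/(4L)$. Then $\E\int_0^\tau|Z_t|^{m-2}\dd t\le Cr^m$, where $C$ depends only on $m$ and $\theta$.
\item For compact $\Gamma\subset\cS$ and $T<\infty$, every solution satisfies
\[
\E\int_0^T\mathbf 1_\Gamma(X_t)\sum_{i<j}|X^i_t-X^j_t|^{m-2}\dd t\le C.
\]
The same bound holds for $X^n$, uniformly in $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f(z)=(|z|^2+\eps)^{m/2}$ with $0<\eps\le1$. Since $b(z)\cdot z\ge-\theta/2$,
\begin{equation}\label{eq:occ}
\frac12\Delta f+(b+g)\cdot\nabla f\ge\frac m2\,(m-\theta-2L|z|)\,(|z|^2+\eps)^{m/2-1}.
\end{equation}
Taking expectations in \eqref{eq:pair} and letting $\eps\downarrow0$ proves (i).

For (ii), let $\varphi\in\cD_c$ be nonnegative and supported in a small chart. We have $|\nabla_{z_e}\varphi|\le C|z_e|$ and $|z||\nabla f|\le mf$. Hence \eqref{eq:occ} gives
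\[
\cG\bigl(\varphi f(z_e)\bigr)\ge c\,\varphi\,(|z_e|^2+\eps)^{m/2-1}-C.
\]
The same inequality holds for $\cG_n$, with constants independent of $n$ and $\eps$. Integrate it along the process, take expectations, let $\eps\downarrow0$, and cover $\Gamma$ by finitely many charts.
\end{proof}

\begin{lemma}[Weak solutions]\label{lem:weak}
Map the complement of $\cS$ to $\dagger$. Then the laws of $X^n$ are tight in $C([0,\infty);\cS\cup\{\dagger\})$. Every limit point of $(X^n,B)$ gives a solution when its first component is stopped at $\dagger$. If $\theta<1$, every solution is classical on $[0,\zeta)$.
\end{lemma}

\begin{proof}
For $\varphi\in\cD_c$ the functions $\cG_n\varphi$ are uniformly bounded, so the processes $\varphi(X^n)$ are tight. A countable separating family embeds the compact state space in $\R^{\mathbb N}$, and tightness follows.

Let $(X,B)$ be a limit point, realized as an almost sure limit. Then $B$ is a Brownian motion for the filtration generated by $(X,B)$. By Lemma \ref{lem:occ}(ii) and Fatou's lemma, $X$ spends zero time at collisions in $\cS$. Hence $\cG_n\varphi(X^n_t)\to\cG\varphi(X_t)$ boundedly for almost every $t$. The stochastic integrals converge because $\nabla\varphi$ is bounded and continuous. This gives \eqref{eq:ito}, which is preserved by stopping at $\dagger$.

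Finally, let $\theta<1$, and let $\varphi$ be any smooth function with compact support in a chart. Replace each argument $z_e$ by $\psi(|z_e|/\eps)z_e$. For small $\eps$ this produces $\varphi_\eps\in\cD_c$ with
\[
|\nabla\varphi_\eps|\le C,\qquad|\cG\varphi_\eps|\le C\Bigl(1+\sum_e|z_e|^{-1}\Bigr).
\]
Lemma \ref{lem:occ}(ii) with $m=1$ allows us to let $\eps\downarrow0$ in \eqref{eq:ito}. So \eqref{eq:ito} holds for all $\varphi\in C^\infty_c(\cS)$, with absolutely convergent integrals. This is \eqref{eq:main} on $[0,\zeta)$.
\end{proof}

\section{Reduction to a stability condition}\label{sec3}

This section isolates the one property of pair processes that uniqueness requires. It will be verified in Section \ref{sec5}. Set
\begin{equation}\label{eq:lambda}
(\lambda,q)=(1,2)\quad\text{if }\theta<1,\qquad(\lambda,q)=(2,1)\quad\text{if }1\le\theta<2.
\end{equation}
In both cases $\lambda>\theta$ and $\lambda q=2$. We write $\|\cdot\|_\tau$ for the norm of $L^q(0,\tau)$.

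\medskip
\noindent\textbf{Condition ST.} For all $L\ge1$ and $a\in(0,1)$ there is $r_0>0$ with the following property. Let $0<\eta\le1/4$, and let $Z,Z'$ be pair processes up to a stopping time $\tau\le1$, with the same noise and with drifts $g,g'$. Suppose that, almost surely on $[0,\tau]$,
\begin{equation}\label{eq:ST}
Z_0=Z_0',\qquad|Z|,|Z'|\le r_0,\qquad|g|,|g'|\le L,\qquad\|g-g'\|_\tau\le L\eta.
\end{equation}
Then $\Pp(\|Z-Z'\|_\tau\ge a\eta)\le a$.

\begin{theorem}[Consequences of stability]\label{thm:red}
Assume ST. Then pathwise uniqueness and strong existence hold for \eqref{eq:main}. If also $\zeta=\infty$ almost surely, then $X^n\to X$ in probability, uniformly on bounded time intervals.
\end{theorem}

\begin{proof}
\noindent\textbf{Step 1. Agreement with probability one half.}
Fix $\bar x\in\cS$ and its constant $L$, and take $r_0$ from ST with $a=1/N$. Choose a chart radius $r\le r_0$ with $L\sqrt r\le1/2$. Let $X,X'$ be solutions with the same noise and the same, possibly random, initial point in $B(\bar x,r)$. Let $\tau$ be the minimum of $r$ and the first time at which either process leaves the chart. For $0<\eta\le1/4$ put
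\[
\tau_\eta=\tau\wedge\inf\{t\le\tau:\|X-X'\|_t\ge\eta\}.
\]
On $[0,\tau_\eta]$ we have $|y(X)-y(X')|\le L\eta$, and therefore
\[
\|y(X)-y(X')\|_{\tau_\eta}\le L\sqrt r\,\eta\le\eta/2.
\]
There are at most $N/2$ pairs in $\cP$. So if $\|X-X'\|_\tau\ge\eta$, then $\|z_e(X)-z_e(X')\|_{\tau_\eta}\ge\eta/N$ for some $e\in\cP$. For each $e$, the processes $z_e(X)$ and $z_e(X')$ satisfy \eqref{eq:ST} up to $\tau_\eta$. Hence $\Pp(\|X-X'\|_\tau\ge\eta)\le1/2$. Letting $\eta\downarrow0$ gives
\begin{equation}\label{eq:half}
\Pp(X=X'\text{ on }[0,\tau])\ge1/2.
\end{equation}

\noindent\textbf{Step 2. Pathwise uniqueness.}
Let $X,X'$ be solutions from $x_0$ with the same noise, and consider the stopping time $\sigma=\inf\{t:X_t\ne X'_t\}$. On $\{\sigma<\infty\}$ we have $X_\sigma=X'_\sigma$, and this point lies in $\cS$ because $\dagger$ is absorbing. Countably many of the charts chosen in Step 1 cover $\cS$. If $\Pp(\sigma<\infty)>0$, then for one of them the event $\{\sigma<\infty,\ X_\sigma\in B(\bar x,r)\}$ has positive probability.

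Condition on this event and shift time by $\sigma$. We obtain two solutions as in Step 1 that almost surely agree on no interval $[0,t]$ with $t>0$. Since $\tau>0$, this contradicts \eqref{eq:half}.

\medskip
\noindent\textbf{Step 3. Strong existence and convergence.}
Lemma \ref{lem:weak} provides a weak solution, and we apply the Yamada--Watanabe argument; see \citet{Kur} for a general formulation. Two copies of the solution that are conditionally independent given $B$ solve \eqref{eq:ito} in their joint filtration. By Step 2 they coincide. The solution is therefore an adapted function of $B$.

Suppose that $\zeta=\infty$, and let $X$ be this strong solution. We argue as in \citet{GK}. The triples $(X^n,X,B)$ are tight. By Lemma \ref{lem:weak} and Step 2, the first two components of any limit point are equal. Thus $X^n\to X$ in probability in $C([0,\infty);\cS\cup\{\dagger\})$. Since $X([0,T])$ is a compact subset of $\cS$, the convergence is also uniform on $[0,T]$ in the Euclidean norm.
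\end{proof}

\section{The weighted distance estimate}\label{sec4}

For $z,z'\in\R^2$ put
\[
R=(|z|^2+|z'|^2)^{1/2},\qquad\bn=\nabla_z+\nabla_{z'},\qquad
\cL=\frac12\bn\cdot\bn+b(z)\cdot\nabla_z+b(z')\cdot\nabla_{z'}.
\]
Away from collisions, $\cL$ is the generator of two pair processes with a common noise and $g=g'=0$. We state the result of this section first and prove it in the subsections that follow.

\begin{proposition}[Weighted distance]\label{prop:V}
There exist $m\in(\theta,1+\theta/2]$ and a continuous function $V\ge0$ on $\R^2\times\R^2$ with the following properties, where $p=m/(1+\lambda)<1$. The function $V$ is homogeneous of degree $m$. It is smooth on the set where $z$, $z'$ and $z-z'$ are nonzero, and on this set:
\begin{enumerate}
\item $V\asymp(|z-z'|R^\lambda)^p$;
\item $\cL V\le-cV/R^2$;
\item $|\bn V|\le CV/R$ and $|\nabla_{z'}V|\le CV/|z-z'|$;
\item for each $\eps>0$ and $j=0,1,2$, the derivatives of order $j$ of $V-|z|^m-|z'|^m$ are bounded by $C_\eps(|z|\wedge|z'|)^{m-j}$ on $\{|z-z'|\ge\eps R\}$.
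\end{enumerate}
\end{proposition}

\subsection{An equation on the cylinder}

Identify $\R^2$ with $\mathbb C$ and write $z/z'=e^{u+i\al}$. The point $(u,\al)$ lies on the cylinder $\cC=\R\times(\R/2\pi\mathbb Z)$, and the diagonal $z=z'$ corresponds to $o=(0,0)$. Let $\rho$ be the distance to $o$. On $\cC\setminus\{o\}$ define
\[
D=\cosh u-\cos\al,\qquad\phi=\log D,\qquad
\cA=\partial_u^2+\partial_\al^2-\theta\phi_\al\partial_\al-\frac{\theta^2}4.
\]
Subscripts $u$ and $\al$ denote derivatives, so that $\phi_u=\sinh u/D$ and $\phi_\al=\sin\al/D$. The function $\phi$ is harmonic, because $D=2|\sinh((u+i\al)/2)|^2$. We also note that
\begin{equation}\label{eq:geom}
|z-z'|^2=2|z||z'|D,\qquad R^2=2|z||z'|\cosh u.
\end{equation}

\begin{lemma}[Functions of degree $\theta$]\label{lem:cyl}
For smooth $F$ on $\cC\setminus\{o\}$,
\[
\cL\bigl[(|z||z'|)^{\theta/2}F\bigr]=(|z||z'|)^{\theta/2-1}D\,\cA F.
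\]
\end{lemma}

\begin{proof}
Let $\ell=\frac12\log(|z||z'|)$. The functions $u,\al,\ell$ are annihilated by $\bn\cdot\bn$. We have $\bn u=K(z)-K(z')$ and $\bn\ell=\frac12(K(z)+K(z'))$, while $\bn\al$ is the rotation of $\bn u$ by $\pi/2$. Writing $\omega=|z||z'|$, we obtain
\begin{gather*}
\omega|\bn u|^2=\omega|\bn\al|^2=2D,\qquad\bn u\cdot\bn\al=0,\qquad\omega|\bn\ell|^2=\tfrac12(\cosh u+\cos\al),\\
\omega\,\bn u\cdot\bn\ell=-\sinh u,\qquad\omega\,\bn\al\cdot\bn\ell=-\sin\al,\\
\omega\,\cL u=\theta\sinh u,\qquad\cL\al=0,\qquad\omega\,\cL\ell=-\tfrac\theta2\cosh u.
\end{gather*}
Apply the chain rule to $e^{\theta\ell}F$. The two terms containing $F_u$ cancel, and what remains is
\[
\omega e^{-\theta\ell}\cL(e^{\theta\ell}F)=D\Delta F-\theta\sin\al\,F_\al-\frac{\theta^2}4DF.\qedhere
\]
\end{proof}

Set $\gamma=\theta/(1+\lambda)$, which is less than $\theta/(1+\theta)$ by \eqref{eq:lambda}. Lemma \ref{lem:barrier} gives a smooth function $H$ on a punctured disc $U=\{0<\rho\le\rho_0\}$ such that
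\begin{equation}\label{eq:H}
H\asymp\rho^\gamma,\qquad|\nabla H|\le C\rho^{\gamma-1},\qquad\cA H\le-c\rho^{\gamma-2}.
\end{equation}

\subsection{A hitting problem}

\begin{lemma}[A monotone solution]\label{lem:h}
There is a smooth $h:\cC\setminus\{o\}\to[0,1]$, even in $u$ and in $\al$, such that $\cA h=0$ and:
\begin{enumerate}
\item $h_\al\sin\al\le0$;
\item $1-h\le C\rho^\gamma$ near $o$;
\item for a constant $\varpi$, the function $h-\varpi e^{-\theta|u|/2}$ and each of its derivatives are $O(e^{-|u|})$ as $|u|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the diffusion with generator $\cA+\theta^2/4$. For small $\eps>0$, let $T_\eps$ be its hitting time of $\{D\le\eps\}$, and set $h_\eps=\E\exp(-\theta^2T_\eps/4)$ as a function of the starting point. This function is continuous and even in each variable. It equals $1$ on $\{D\le\eps\}$ and solves $\cA h_\eps=0$ elsewhere. As $\eps\downarrow0$ it decreases to a function $h$. By interior elliptic estimates, $h$ is smooth and $\cA h=0$.

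For (i), start two copies at $(u,\al)$ and $(u,\al')$ with $\cos\al\ge\cos\al'$. The first coordinate is autonomous, so we may take it to be the same for both. Use independent angular noises until the two cosines meet. Afterwards keep the angles equal up to sign, which is possible because $\phi_\al$ is odd in $\al$. The order of the cosines is preserved, so the first copy reaches $\{D\le\eps\}$ no later than the second. Thus $h_\eps$, and hence $h$, is nondecreasing in $\cos\al$.

For (ii), note that $\cA(1-h_\eps)=-\theta^2/4$. For a large $C$ independent of $\eps$, \eqref{eq:H} shows that $CH-(1-h_\eps)$ is a supersolution on $U\cap\{D>\eps\}$ with nonnegative boundary values. The maximum principle gives $1-h_\eps\le CH$.

For (iii), work on the half-strip $u\ge u_0$, $0\le\al\le\pi$. The function $k=-h_\al$ is nonnegative and vanishes at $\al=0,\pi$. By interior estimates, $k\le C\sin\al$. Differentiating the equation gives $(\cA-\theta\phi_{\al\al})k=0$. Also $\phi_{\al\al}=O(e^{-u})$, and
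\[
(\cA-\theta\phi_{\al\al})(e^{\pm u}\sin\al)=\Bigl(-\frac{\theta^2}4+O(e^{-u})\Bigr)e^{\pm u}\sin\al.
\]
For large $u_0$, the maximum principle therefore gives $k\le(Ce^{u_0-u}+\eps e^u)\sin\al$ for every $\eps>0$. Hence $h_\al=O(e^{-u})$.

The angular mean $\bar h$ is bounded and satisfies $\bar h''-\theta^2\bar h/4=O(e^{-2u})$. It follows that $\bar h=\varpi e^{-\theta u/2}+O(e^{-2u})$ for some $\varpi$, and so $h-\varpi e^{-\theta u/2}=O(e^{-u})$. This difference is annihilated by $\cA$, so interior estimates give the same bound for its derivatives.
\end{proof}

\subsection{The flux identity}

Define
\begin{equation}\label{eq:F0}
F^0=2\cosh(\theta u/2)-2h=e^{\theta|u|/2}-(2\varpi-1)e^{-\theta|u|/2}+O(e^{-|u|}).
\end{equation}
Then $F^0\ge0$ and $\cA F^0=0$. Near $o$, Lemma \ref{lem:h}(ii) and rescaled interior estimates give
\begin{equation}\label{eq:F0o}
F^0=O(\rho^\gamma),\qquad|\nabla F^0|=O(\rho^{\gamma-1}).
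\end{equation}
As $z'\to0$, the function $(|z||z'|)^{\theta/2}F^0$ behaves like $|z|^\theta-(2\varpi-1)|z'|^\theta$. The sign of $2\varpi-1$ thus determines whether a collision of one solution raises or lowers it. The next lemma is the central step of the article.

\begin{lemma}[Sign of the collision term]\label{lem:flux}
For every $\theta\in(0,2)$, we have $\varpi>1/2$.
\end{lemma}

\begin{proof}
Write $F=F^0$, and put
\[
G=\cosh(\theta u/2)+\sinh(\theta u/2)\,\phi_u.
\]
Since $\phi$ is harmonic,
\[
\Delta G=\frac{\theta^2}4G-\theta\cosh(\theta u/2)\,\phi_{\al\al},\qquad\text{whereas}\qquad
\Delta F=\frac{\theta^2}4F+\theta\phi_\al F_\al.
\]
Consequently the vector field
\[
J=\bigl(GF_u-FG_u,\ \ GF_\al-FG_\al-\theta\cosh(\theta u/2)\,\phi_\al F\bigr)
\]
satisfies
\begin{equation}\label{eq:div}
\operatorname{div}J=\theta\sinh(\theta u/2)\,\phi_u\phi_\al F_\al
=-2\theta\,\frac{\sinh(\theta u/2)\sinh u}{D^2}\,h_\al\sin\al\ge0,
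\end{equation}
by Lemma \ref{lem:h}(i). The divergence is not identically zero. Otherwise $h$ would depend on $u$ alone and be a bounded solution of $h''=\theta^2h/4$ on $\R$. It would then vanish, contrary to Lemma \ref{lem:h}(ii).

Near $o$ we have $G=O(1)$ and $|\nabla G|+|\phi_\al|=O(1/\rho)$. By \eqref{eq:F0o}, $|J|=O(\rho^{\gamma-1})$, so the flux through a small circle about $o$ tends to zero.

For $u>0$, the function $\phi_u$ is a Poisson kernel in $\al$, with mean $1$. Hence $\int G\dd\al=2\pi e^{\theta u/2}$. Moreover $G$ and $G_u$ are $O(e^{\theta u/2})$ as $u\to\infty$. From \eqref{eq:F0} and its differentiated form,
\[
\int_{-\pi}^{\pi}(GF_u-FG_u)\dd\al=2\pi\theta(2\varpi-1)+O\bigl(e^{(\theta/2-1)u}\bigr).
\]
The error tends to zero because $\theta<2$. By symmetry, the outward flux at the other end is the same. The divergence theorem now gives
\[
4\pi\theta(2\varpi-1)=\int_{\cC}\operatorname{div}J>0.\qedhere
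\]
\end{proof}

\subsection{Construction of the weighted distance}

\begin{proof}[Proof of Proposition \ref{prop:V}]
We use the margin $2\varpi-1$ to turn $F^0$ into a strict supersolution. Put $\nu=1-\theta/2$ and $w=(2\cosh\nu u)^{-\theta/(2\nu)}$. Direct calculation gives
\begin{equation}\label{eq:w}
\cA w=-\frac{\theta\,w}{2\cosh^2\nu u},\qquad w=e^{-\theta|u|/2}+O\bigl(e^{-(2-\theta/2)|u|}\bigr),
\end{equation}
and the expansion may be differentiated.

Let $\Psi$ be smooth, concave and nondecreasing on $[0,\infty)$, with $\Psi(t)=t$ near $0$ and $\Psi(t)=1$ for $t\ge2$. Choose $A$ so large that $t:=AH/w\ge2$ near the circle $\rho=\rho_0$. Set $F^1=w\Psi(t)$ in $U$, and $F^1=w$ outside $U$. This function is smooth and positive, and it equals $AH$ near $o$. In $U$,
\[
\cA F^1=A\Psi'(t)\,\cA H+\bigl(\Psi(t)-t\Psi'(t)\bigr)\cA w+w\Psi''(t)|\nabla t|^2<0,
\]
because $\Psi'$ and $\Psi-t\Psi'$ are nonnegative and do not vanish together.

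Now let $F=F^0+(2\varpi-1)F^1$. By Lemma \ref{lem:flux}, $F>0$ and $\cA F<0$. Near $o$,
\begin{equation}\label{eq:Fo}
F\asymp\rho^\gamma,\qquad|\nabla F|\le CF/\rho,\qquad\cA F\le-cF/\rho^2.
\end{equation}
At infinity the terms $e^{-\theta|u|/2}$ in \eqref{eq:F0} and \eqref{eq:w} cancel. Thus, for $|u|\ge1$,
\begin{equation}\label{eq:Finf}
F=e^{\theta|u|/2}(1+E),\qquad\cA F\le-ce^{-2|u|}F,
\end{equation}
where $E$ and each of its derivatives are $O(e^{-(1+\theta/2)|u|})$. These bounds and compactness give $D\cosh u\;\cA F\le-cF$ on all of $\cC\setminus\{o\}$.

Set $\Phi=(|z||z'|)^{\theta/2}F$. Lemma \ref{lem:cyl} and \eqref{eq:geom} yield
\begin{equation}\label{eq:Phi}
\Phi\asymp R^\theta\bigl(|z-z'|/R\bigr)^\gamma=(|z-z'|R^\lambda)^\gamma,\qquad\cL\Phi\le-c\Phi/R^2.
\end{equation}
We also have
\begin{equation}\label{eq:gradPhi}
|\bn\Phi|\le C\Phi/R,\qquad|\nabla_z\Phi|+|\nabla_{z'}\Phi|\le C\Phi/|z-z'|.
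\end{equation}
Indeed, near the diagonal $\rho\asymp|z-z'|/R$ and $|\bn u|=|\bn\al|\le C\rho/R$, while the full gradients of $u$ and $\al$ are $O(1/R)$. There \eqref{eq:gradPhi} follows from \eqref{eq:Fo}. For $u\ge1$ we have $\Phi=|z|^\theta(1+E)$, and the gradient of $E$ in $(z,z')$ is at most
\[
C(|z'|/|z|)^{1+\theta/2}/|z'|\le C/|z|.
\]
The case $u\le-1$ is symmetric. Homogeneity and compactness cover the remaining region.

Finally, let $V=\Phi^{m/\theta}$, extended by continuity. Then
\[
\frac{\cL V}V=\frac m\theta\left[\frac{\cL\Phi}\Phi+\frac12\Bigl(\frac m\theta-1\Bigr)\frac{|\bn\Phi|^2}{\Phi^2}\right].
\]
For $m\in(\theta,1+\theta/2]$ close enough to $\theta$, properties (i)--(iii) follow from \eqref{eq:Phi} and \eqref{eq:gradPhi}. For $u\ge1$,
\[
V-|z|^m-|z'|^m=|z|^m\bigl[(1+E)^{m/\theta}-1-e^{-mu}\bigr].
\]
The bracket and its derivatives in $(u,\al)$ are $O(e^{-mu})$, and $|z|^me^{-mu}=|z'|^m$. Each derivative in $(z,z')$ costs at most a factor $C/|z'|$. This proves (iv) for $u\ge1$. Symmetry, homogeneity and compactness give the rest.
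\end{proof}

\section{Verification of ST}\label{sec5}

We cut $V$ off near the diagonal, at a level set by the size $\eta$ of the perturbation. For $0<\eta\le1/4$ let
\[
\psi_\eta=\psi\Bigl(\frac{|z-z'|}{\eta R}\Bigr),\qquad V_\eta=V\psi_\eta,\qquad V_\eta(0,0)=0.
\]

\begin{lemma}[Regularized distance]\label{lem:reg}
For $z,z'\ne0$, with constants independent of $\eta$,
\begin{gather*}
V\le V_\eta+C\eta^pR^m,\qquad\cL V_\eta\le-c\frac V{R^2}+C\eta^pR^{m-2},\\
|\bn V_\eta|\le C\frac VR,\qquad|\nabla_{z'}V_\eta|\le C\eta^{p-1}R^{m-1}.
\end{gather*}
\end{lemma}

\begin{proof}
Where $|z-z'|\le2\eta R$, we have $V\le C\eta^pR^m$ and $|z|\asymp|z'|\asymp R$. Note that $\bn|z-z'|=0$ and
\[
|b(z)-b(z')|=\frac{\theta|z-z'|}{2|z||z'|}.
\]
View $\psi_\eta$ as a function of $\log|z-z'|-\log R$. Its derivatives in this variable are bounded uniformly in $\eta$, so
\[
|\bn\psi_\eta|\le C/R,\qquad|\cL\psi_\eta|\le C/R^2,\qquad|\nabla_{z'}\psi_\eta|\le C/|z-z'|.
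\]
The first three assertions follow from the product rule and Proposition \ref{prop:V}. For the last, $|z-z'|\ge\eta R$ on the support of $V_\eta$. Since $p<1$, we have there
\[
|\nabla_{z'}V_\eta|\le C|z-z'|^{p-1}R^{\lambda p}\le C\eta^{p-1}R^{m-1}.\qedhere
\]
\end{proof}

\begin{lemma}[It\^o's formula through collisions]\label{lem:itoV}
Assume \eqref{eq:ST} with $r_0\le(m-\theta)/(4L)$. Then on $[0,\tau]$,
\[
\dd V_\eta(Z,Z')=\bn V_\eta\cdot\dd W+\bigl[\cL V_\eta+g\cdot\bn V_\eta+(g'-g)\cdot\nabla_{z'}V_\eta\bigr]\dd t,
\]
and the stochastic integral is a square-integrable martingale.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\eta$. Put $s=|z|\wedge|z'|$. By Lemma \ref{lem:occ}(i),
\begin{equation}\label{eq:s}
\E\int_0^\tau s(Z_t,Z'_t)^{m-2}\dd t<\infty.
\end{equation}
In particular, the integrands in the statement are defined for almost every $t$. By Proposition \ref{prop:V}(iv), the derivatives of order $j\le2$ of $Q=V_\eta-|z|^m-|z'|^m$ are bounded by $Cs^{m-j}$ on $\{s>0\}$. The same bounds hold, uniformly in $\eps$, for the smooth functions
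\[
Q_\eps=\psi(|z|/\eps)\,\psi(|z'|/\eps)\,Q.
\]

It\^o's formula applies to $Q_\eps(Z,Z')$. To see this, let $f(z)=\psi(4|z|/\eps)z$. Then $Q_\eps(Z,Z')=Q_\eps(f(Z),f(Z'))$, and $f(Z),f(Z')$ are semimartingales by \eqref{eq:pair}. Near the support of $Q_\eps$, the map $f$ is the identity in both variables.

The drift of $Q_\eps(Z,Z')$ and the square of its diffusion coefficient are bounded by $Cs^{m-2}$. By \eqref{eq:s} and dominated convergence, the formula passes to the limit $Q$. The same argument with a single cutoff applies to $|z|^m$ and to $|z'|^m$. Adding the three formulas proves the lemma.
\end{proof}

\begin{proposition}[Stability of pair processes]\label{prop:ST}
Condition ST holds for every $\theta\in(0,2)$.
\end{proposition}

\begin{proof}
Assume \eqref{eq:ST}, and evaluate $V$, $V_\eta$ and $R$ along $(Z,Z')$. Constants now depend only on $\theta$ and $L$. If $r_0$ is small, the bound $|g\cdot\bn V_\eta|\le CLV/R$ is absorbed by the term $-cV/R^2$. Since $V_\eta$ starts at zero, Lemmas \ref{lem:reg} and \ref{lem:itoV} give
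\begin{equation}\label{eq:energy}
V_\eta(t)+c\int_0^t\frac V{R^2}\dd s\le M_t+C\eta^p\Lambda,\qquad t\le\tau,
\end{equation}
where $M$ is a martingale started at zero and
\[
\Lambda=\int_0^\tau\Bigl(R^{m-2}+\frac{|g-g'|}\eta R^{m-1}\Bigr)\dd s.
\]

By Lemma \ref{lem:occ}(i), the first term of $\Lambda$ has expectation at most $Cr_0^m$. If $\theta\ge1$, then $q=1$ and $m>1$, so the second term contributes at most $Cr_0^{m-1}$. If $\theta<1$, then $q=2$, and we use
\[
\frac{|g-g'|}\eta R^{m-1}\le\frac{|g-g'|^2}{\eta^2}R^m+R^{m-2}.
\]
In both cases $\E\Lambda\le Cr_0^\mu$ for some $\mu\in(0,m]$.

Let $Y=\sup_{t\le\tau}V+\int_0^\tau VR^{-2}\dd t$. Stop \eqref{eq:energy} when its left side first reaches a given level, and take expectations. Together with $V\le V_\eta+C\eta^pr_0^m$, this gives
\[
\Pp(Y\ge\xi)\le C\eta^pr_0^\mu/\xi,\qquad\xi>0.
\]
Since $\lambda q=2$, Proposition \ref{prop:V}(i) gives $|Z-Z'|^q\le CV^{q/p}R^{-2}$. As $q/p>1$,
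\[
\|Z-Z'\|_\tau^q\le C\Bigl(\sup_{t\le\tau}V\Bigr)^{q/p-1}\int_0^\tau\frac V{R^2}\dd t\le CY^{q/p}.
\]
Therefore $\Pp(\|Z-Z'\|_\tau\ge a\eta)\le Ca^{-p}r_0^\mu$. The right side does not depend on $\eta$, and it is at most $a$ when $r_0$ is small.
\end{proof}

\section{Absence of triple collisions}\label{sec6}

The next argument uses the backward induction on clusters of \citet{FJ}. We give it in full because our signs and our notion of solution are more general than theirs.

\begin{proposition}[Infinite lifetime]\label{prop:life}
Under Assumption \ref{ass}, every solution has $\zeta=\infty$ almost surely.
\end{proposition}

\begin{proof}
Fix $T$. The function $|x|^2$ belongs to $\cD(\cS)$ and $\cG|x|^2$ is bounded. Hence $X$ is almost surely bounded on $[0,T\wedge\zeta)$.

For a set $S$ of indices, let $x_S$ be the mean of $(x^i)_{i\in S}$, and put $I_S=\sum_{i\in S}|x^i-x_S|^2$. Call $S$ \emph{forbidden} if $|S|\ge3$ or if $S$ is a repelling pair. In either case $\delta(S)\ge2$. We show by downward induction on $|S|$ that, for forbidden $S$,
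\begin{equation}\label{eq:inf}
\inf_{t<T\wedge\zeta}I_S(X_t)>0\quad\text{almost surely}.
\end{equation}

Suppose that this holds for all $S'\supsetneq S$. Let $O_\eps\subset\cS$ be the set on which $I_{S'}>\eps$ for all such $S'$. We have $I_{S\cup\{j\}}\le I_S+|x^j-x_S|^2$. So there is $\eps'>0$ such that, on $O_\eps\cap\{I_S\le\eps'\}$, the particles in $S$ are a fixed positive distance from all the others. On this set, away from collisions,
\[
\cG I_S=\delta(S)+O(\sqrt{I_S}),\qquad|\nabla I_S|^2=4I_S.
\]

Choose a smooth $f$ on $(0,\infty)$ that equals $-\log I-A\sqrt I$ near $0$ and is constant on $[\eps'/2,\infty)$. Then $f(I_S)\in\cD(O_\eps)$. For small $I_S$,
\[
\cG f(I_S)\le\frac{2-\delta(S)}{I_S}+\frac{C-A(\delta(S)-1)/2}{\sqrt{I_S}}+CA.
\]
If $A$ is large, $\cG f(I_S)$ is therefore bounded above on $O_\eps$ away from collisions. Collisions take zero time, by Lemma \ref{lem:occ}(ii). Thus $f(I_S(X_t))-Ct$ is a local supermartingale before $T\wedge\zeta$ and before the exit time from $O_{2\eps}$. It is bounded below, so its paths are almost surely bounded on that interval. By the induction hypothesis, $X$ remains in $O_{2\eps}$ on $[0,T\wedge\zeta)$ for some random $\eps>0$. This proves \eqref{eq:inf}.

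It follows that $X$ stays in a compact subset of $\cS$ on $[0,T\wedge\zeta)$. By continuity, $\zeta>T$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:global}]
Proposition \ref{prop:ST} and Theorem \ref{thm:red} give strong existence and pathwise uniqueness. By Lemma \ref{lem:weak}, the solution is classical when $\theta<1$. Under Assumption \ref{ass}, Proposition \ref{prop:life} gives $\zeta=\infty$, and the convergence of $X^n$ follows from Theorem \ref{thm:red}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $|S|=k\ge3$. For \eqref{eq:KS} we have $\delta(S)=(k-1)(2-k\theta/2)$. This is at least $2$ exactly when $\theta\le4(k-2)/(k(k-1))$. The last expression is nonincreasing over integers $k\ge3$ and is at most $2/3$. With $\theta=\chi/(2\pi N)$, Assumption \ref{ass} is therefore equivalent to $\chi\le8\pi(N-2)/(N-1)$, and it implies $\theta<1$. This proves (i).

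For $N=2$ the assumption is empty, and $\theta<2$ means $\chi<8\pi$. This proves (ii).

For the Coulomb gas,
\[
\sum_{i,j\in S,\ i<j}\kappa_{ij}=\frac12\Bigl(k-\Bigl(\sum_{i\in S}s_i\Bigr)^2\Bigr)\le\lfloor k/2\rfloor.
\]
Hence $\delta(S)>2\lceil k/2\rceil-2\ge2$ for all $\theta<2$, which proves (iii).
\end{proof}

\appendix
\section{The barrier near the diagonal}

\begin{lemma}[Local supersolution]\label{lem:barrier}
Let $\beta=1/(1+\theta)$ and $0<\gamma<\theta\beta$. Then $H=(u^2+\beta\al^2)^{\gamma/2}$ satisfies \eqref{eq:H} on a sufficiently small punctured disc about $o$.
\end{lemma}

\begin{proof}
Only the bound on $\cA H$ needs proof. Put $P=u^2+\beta\al^2$, so that $\beta\rho^2\le P\le\rho^2$. Since $1-\beta=\theta\beta$,
\[
\Delta\log P=\frac{2\theta\beta(\beta\al^2-u^2)}{P^2},\qquad
\frac{2\theta\al}{\rho^2}\,\partial_\al\log P=\frac{4\theta\beta\al^2}{\rho^2P}\ge\frac{4\theta\beta^2\al^2}{P^2}.
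\]
The first quantity minus the second is at most $-2\theta\beta/P$. Also $|\nabla\log P|^2\le4/P$ and $\phi_\al=2\al/\rho^2+O(\rho)$. Therefore
\[
\frac{\cA H}H\le-\frac{\gamma(\theta\beta-\gamma)}P+O(1),
\]
which gives the claim for small $\rho$.
\end{proof}

\end{document}
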